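\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Wh}{\mathbb{W}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Zg}{\mathcal{Z}(\mathfrak{g})}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pair}[1]{\langle #1\rangle}

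\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Mean square and optimal integrability\\ of Bessel distributions on real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected quasi-split semisimple real group with maximal unipotent subgroup $N$. We prove a limit formula for the mean square of Bessel functions and Kloosterman orbital integrals at their deepest singularity. The mass at scale $\eta$ has order $\eta^{\dim N}$, and its limiting distribution is the image, under the Toda tau functions, of Lebesgue measure on the components of a regular nilpotent centralizer. This is square-root cancellation on average, in every Lie type. It implies the local integrability of Bessel distributions with a sharp weight. In types $A$, $B$, $C$ and $G_2$ we also find the exact range of $p$ for which the Bessel distribution of a unitary representation is locally $L^p$; for $\mathrm{SL}_n(\R)$ and $\mathrm{SL}_n(\CC)$ it is $p<(2n+2)/(2n-1)$. The proofs rest on the Kazhdan filtration of the quantum Toda lattice.
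\end{abstract}

{\scriptsize
\begin{tabular}{ll}
\textbf{MSC (2020)} & Primary 22E45; Secondary 11F70, 16S32, 22E30\\
\textbf{Keywords} & Bessel distributions, Kloosterman integrals, quantum Toda lattice, universal centralizer.
\end{tabular}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $G\neq 1$ be a simply connected quasi-split semisimple group over $\R$. Complex groups are included by restriction of scalars. Fix a Borel subgroup $B=TN$ and a non-degenerate unitary character $\Psi$ of $N(\R)$. A distribution $u$ on $G(\R)$ is \emph{bi-Whittaker} if $u(n_1gn_2)=\Psi(n_1)\Psi(n_2)u(g)$. The main examples are the Bessel distributions $B_\pi$ of irreducible generic representations. They appear on the spectral side of the Kuznetsov formula, whose geometric side involves Kloosterman orbital integrals.

A Bessel distribution is real analytic on the open Bruhat cell \cite{Ba01}, and the problem is to understand its size near the other cells. Li \cite{Li26} approached the underlying differential equations through the quantum Toda lattice $\Wh$, the algebra of differential operators acting on bi-Whittaker distributions. He proved a minimal extension theorem for sufficiently regular infinitesimal characters, and named local integrability as a possible use of such results.

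For characters of representations one knows local integrability \cite{HC65} and the leading behavior at the identity \cite{BV80}, and optimal $L^p$ exponents are studied in \cite{GGH23}. Characters are elementary functions on Cartan subgroups. Bessel functions instead solve an irregular system, and much less is known about them. Over $p$-adic fields, local integrability is due to Miao \cite{Mi22} for $\mathrm{GL}_n$ and to Cai--Chai--Liu--Yang \cite{CCLY26} for split groups. The latter proof combines germ expansions \cite{CCL26} with a power saving for Kloosterman sums, and does not determine the true order of magnitude. Over $\R$ and $\CC$, explicit formulas settle the case of $\mathrm{GL}_2$ \cite{BM05,CQ20}. For $\mathrm{GL}_n(\R)$ there are series and integral representations of Bessel functions \cite{Bu23,Ki26}, but we know of no published proof of local integrability in higher rank. This article gives sharp results on the size of archimedean Bessel functions in arbitrary rank.

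\subsection{Main results and idea of proofs}
Put $\ell=\dim N$ and $r=\dim T$, and let $m_1,\dots,m_r$ be the exponents of $G_\CC$. Let $\omega_i$ ($i\in I$) be the fundamental weights. Define $\Delta_i\in\CC[G]$ by $\Delta_i(n_1\dot w_0tn_2)=\omega_i(t)$, and put
\[ \Delta=\prod_i\Delta_i,\qquad d_i=\pair{\omega_i,2\check\rho},\qquad d=\sum_i d_i,\qquad p_G=\frac{2d}{2d-\ell}=1+\frac{\sum m_k}{\sum m_k^2}. \]
The $\Delta_i$ are the coordinates of a morphism $\tau$ from $G$ to the affine space $\A=\operatorname{Spec}\R[G]^{N\times N}$, which contains $T$ as the open set $\Delta\ne0$. On $\A(\R)$ we use the dilations $\eta\cdot a=(\eta^{d_i}a_i)_i$ and the gauge $\sigma(a)=\max_i|a_i|^{1/d_i}$. For a function $\chi$ on $\A(\R)$ write $\chi_\eta(a)=\chi(\eta^{-1}\cdot a)$.

A bi-Whittaker distribution $u$ and a test function $f$ on $G(\R)$ give rise to
\begin{equation}\label{eq:phi}
\phi_u(t)=|\Delta(t)|\,u(\dot w_0t),\qquad
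\phi_f(t)=|\Delta(t)|\iint f(n_1\dot w_0tn_2)\overline{\Psi(n_1)\Psi(n_2)}\,dn_1\,dn_2
\end{equation}
on $T(\R)$. Let $\e\in\fn^-(\R)$ be the regular nilpotent attached to $\Psi$, with centralizer $\fg_\e$.

\begin{theorem}[= Theorems \ref{thm:limit} + \ref{thm:sharp}]\label{thm:A}
There are linear forms $L_z$, indexed by $z\in Z_G(\R)$, with the following property. Let each of $\phi,\phi'$ be of the form $\phi_f$, or of the form $\phi_u$ with $u$ finite under $\Zg$. Then for $\chi\in C_c^\infty(\A(\R))$ and $\eta\to0$,
\[ \int_{T(\R)}\chi_\eta\,\phi\,\overline{\phi'}\,dt=\eta^{\ell}\sum_{z}L_z(\phi)\overline{L_z(\phi')}\int_{\fg_\e(\R)}\chi\bigl(\tau(z\exp y)\bigr)\,dy+O(\eta^{\ell+1}). \]
If $\pi$ is irreducible, unitary and generic, the numbers $L_z(\phi_{B_\pi})$ are not all zero.
\end{theorem}

The polynomials $\Delta_i(\exp y)$ are the tau functions of the nilpotent Toda lattice. Taking absolute values inside the integral \eqref{eq:phi} gives no decay at all as $\eta\to0$. The theorem gives a saving of $\eta^{1/2}$ for each positive root, in mean square, and no more than this holds in general. The first consequence is a sharp regularity theorem.

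\begin{theorem}[= Theorem \ref{thm:sharp}]\label{thm:B}
Every $\Zg$-finite bi-Whittaker distribution $u$ is a locally integrable function, and so is $(\sigma\circ\tau)^{-s}u$ for all $s<\ell/2$. If $\pi$ is irreducible, unitary and generic, then $(\sigma\circ\tau)^{-\ell/2}B_\pi\notin L^1_{\mathrm{loc}}$ and $B_\pi\notin L^{p_G}_{\mathrm{loc}}$.
\end{theorem}

\begin{theorem}[= Theorem \ref{thm:Lp}]\label{thm:C}
Suppose that $G$ is almost simple over $\R$ and that the factors of $G_\CC$ have type $A$, $B$, $C$ or $G_2$. Then every $\Zg$-finite bi-Whittaker distribution is locally $L^p$ for $1\le p<p_G$. Hence, for $\pi$ irreducible, unitary and generic, $B_\pi\in L^p_{\mathrm{loc}}$ if and only if $p<p_G$.
\end{theorem}

Thus the critical exponent is $1+\frac3{2n-1}$ in type $A_{n-1}$, it is $1+\frac{3n}{4n^2-1}$ in types $B_n$ and $C_n$, and it is $\frac{16}{13}$ in type $G_2$. Theorems \ref{thm:A} and \ref{thm:B} hold in all types. We do not know whether Theorem \ref{thm:C} holds in types $D$, $E$, $F$, and we prove the non-vanishing in Theorem \ref{thm:A} only for unitary $\pi$.

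As in \cite{Li26}, the starting point is Ginzburg's isomorphism between $\gr\Wh$ and the coordinate ring of the universal centralizer \cite{Gin18}. The Kazhdan filtration is unbounded below, and we give this an analytic meaning: an operator of degree $j$ has size $\eta^{-j}$ where $\sigma\asymp\eta$. There are two main steps.
\begin{itemize}
\item On the nilpotent fiber of the universal centralizer, the Hamiltonian flows of the invariant polynomials are translations, and dilation has divergence $\sum m_k=\ell$. Lifting this fact to $\Wh$ gives a differential equation in $\eta$ for the mass at scale $\eta$, with exponent $\ell$. Positivity then identifies the limit. The method is that of semiclassical defect measures (see \cite{Zw12}), but it is carried out inside $\Wh$ and therefore remains valid across the singular set $\Delta=0$.
\item For Theorem \ref{thm:C} one must follow the mass through a chain of Levi subgroups, each at its own scale. We put the differential equations in a normal form at each step. This requires a transversality property, which we deduce from Euler's identity for continuants.
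\end{itemize}

\subsection{Outline of this article}
Section \ref{sec:Z} concerns the universal centralizer and Section \ref{sec:W} the algebra $\Wh$. In Section \ref{sec:L2} we prove square-integrability and justify integration by parts. Section \ref{sec:limit} contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}. Theorem \ref{thm:C} is proved in Section \ref{sec:Lp}.

\subsection{Conventions}
Lie algebras, roots and algebras of operators are complex. Complex conjugation acts on $I$, and we call a subset \emph{stable} if it is preserved. We fix $\dot w_0\in G(\R)$ representing the longest Weyl element. Haar measures are chosen so that $dg=|\Delta(t)|^2dn_1\,dt\,dn_2$ on the open cell, and distributions are regarded as generalized functions. The pairing $\pair{\cdot,\cdot}$ is conjugate-linear in the second variable, and $P^*$ is the formal adjoint. For a multi-index $\beta$ put $\tau^\beta=\prod\Delta_i^{\beta_i}$ and $d(\beta)=\sum\beta_id_i$.

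We identify $\fg$ with $\fg^*$ by $\sqrt{-1}$ times the Killing form. Then $d\Psi$ is given by a real element $\e$, a sum of negative simple root vectors, which we complete to a real triple $(\e,-2\check\rho,\mathsf f)$.

For the sake of induction, Sections \ref{sec:W}, \ref{sec:L2} and \ref{sec:Lp} allow different non-degenerate unitary characters on the left and on the right. Translation by an element of $T(\CC)$ reduces every purely algebraic statement to the case of equal characters.

\section{Universal centralizer}\label{sec:Z}
\subsection{The nilpotent fiber}
We recall some facts from \cite{Ko79}, \cite[Section 2]{Gin18} and \cite[Section 4]{Li26}. Let $\mathscr S=\e+\fg_{\mathsf f}$ and $\fc=\operatorname{Spec}\CC[\fg]^G$. Then $N\times\mathscr S\simeq\e+\fb$ and $\mathscr S\simeq\fc$. The universal centralizer
\[ \fZ=\{(x,g)\in\mathscr S\times G:\Ad(g)x=x\}\simeq\{(x,g):x,\ \Ad(g)x\in\e+\fb\}/(N\times N) \]
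is a smooth affine symplectic variety, and $\kappa:\fZ\to\fc$ is a smooth group scheme. The ring $\CC[\fZ]$ is graded. Basic invariants $h_1,\dots,h_r$ have degrees $m_k+1$, the function $\Delta_i$ has degree $-d_i$, and the Poisson bracket has degree $-1$. The open set $\Delta\neq0$ is dense and equals $\mathrm T^*T$. On it, $\kappa(t,p)$ is the class of the Toda matrix
\begin{equation}\label{eq:toda}
\e+p+\Ad(\dot w_0t)^{-1}\e .
\end{equation}

The scheme-theoretic fiber $\Lambda=\kappa^{-1}(0)$ is $Z_G\times\exp\fg_\e$. The vector fields $\{h_k,\cdot\}$ restrict to a homogeneous basis of the invariant vector fields on $\Lambda$. Extend the dual coordinates to functions $\bar y_k\in\CC[\fZ]$ of degree $-m_k$. For $a$ of degree $j$ we then have
\begin{equation}\label{eq:classical}
\{h_k,\bar y_{k'}\}=\delta_{kk'},\qquad \sum_km_k\bar y_k\{h_k,a\}=-ja\qquad\text{on }\Lambda .
\end{equation}
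Note that $\CC[\Lambda]$ lies in degrees $\le0$, and that $\sum m_k=\ell$.

\subsection{Finiteness}
The next lemma is presumably known to experts; compare \cite[Lemma 3.5]{Jin22}.

\begin{lemma}\label{lem:finite}
The morphism $(\tau,\kappa):\fZ\to\A\times\fc$ is finite.
\end{lemma}
\begin{proof}
It is affine, so it suffices to check properness. Let $(x,g)$ be a point over $\CC((\varpi))$ such that $x$ and all $\Delta_i(g)$ are integral. Write $g=ktn$ with $k\in G(\CC[[\varpi]])$, and let $\mu$ be the coweight of $t$. The element $\Ad(k^{-1})x=\Ad(tn)x$ is integral and lies in $\Ad(t)\e+\fb$. Thus $\mu$ is antidominant.

Suppose $\pair{\alpha_i,\mu}<0$, so that $\pair{\omega_i,\mu}<0$. Modulo $\varpi$, the element $\Ad(k^{-1})x$ lies in the maximal parabolic subalgebra $\mathfrak p_i$ attached to $\omega_i$. If the reduction of $k$ lies in $N\dot wB$, then $\Ad(\dot w)\mathfrak p_i$ meets $\e+\fb$. Being $T$-stable, it contains $\fb^-$. So $w\omega_i=w_0\omega_i$ and $\Delta_i(k)$ is a unit. Then $\Delta_i(g)=\Delta_i(k)\omega_i(t)$ is not integral, a contradiction.

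Hence $\mu=0$ and $\Ad(n)x$ is integral. Since $N\times\mathscr S\simeq\e+\fb$, so is $n$.
\end{proof}

\begin{lemma}\label{lem:section}
The elements of negative degree generate the ideal of $Z_G\times\fc$ in $\CC[\fZ]$. As a set, $Z_G\times\fc$ is the zero locus of $\tau$.
\end{lemma}
\begin{proof}
The quotient by those elements is non-negatively graded, and modulo the $h_k$ it is $\CC[Z_G]$. It is therefore generated over $\CC[\fc]$ by $|Z_G|$ elements, so its surjection onto $\CC[Z_G\times\fc]$ is bijective. By Lemma \ref{lem:finite}, the degrees in $\CC[\fZ]/(\Delta_i)_i$ are bounded below, so elements of negative degree are nilpotent there.
\end{proof}

\section{Properties of \texorpdfstring{$\Wh$}{W}}\label{sec:W}
\subsection{Filtration and finiteness}
Let $\fn^\psi\subset D(G)$ be the Lie algebra, of dimension $2\ell$, of first order operators expressing the bi-Whittaker condition. The algebra $\Wh=(D(G)/D(G)\fn^\psi)^{N\times N}$ acts on bi-Whittaker distributions. It contains $\CC[\A]$ and $\Zg$. Restriction to the open cell gives $\Wh[\Delta^{-1}]=D(T)$, normalized so that $P\phi_u=\phi_{Pu}$.

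We use the Kazhdan filtration $\F_\bullet\Wh$, with the indices of \cite{Gin18,Li26} halved. It is separating, and $\gr\Wh=\CC[\fZ]$ as graded Poisson algebras, with $\gr\Zg=\CC[\fc]$ \cite[Theorem 1.2.2, Corollary 4.3.2]{Gin18}. The same construction on the open cell filters $D(T)$ by giving $\ft$ degree $1$ and a character $\mu$ degree $-\pair{\mu,2\check\rho}$. The map $\Wh\to D(T)$ induces the restriction $\CC[\fZ]\hookrightarrow\CC[\mathrm T^*T]$. Hence it is injective and $\F_j\Wh=\Wh\cap\F_jD(T)$.

Choose lifts $H_k\in\Zg\cap\F_{m_k+1}\Wh$ of $h_k$ and $y_k\in\F_{-m_k}\Wh$ of $\bar y_k$. As $\CC[\Lambda]$ has no positive degrees,
\begin{equation}\label{eq:gen}
\F_j\Wh=\F_{j-1}\Wh+\sum_k(\F_{j-m_k-1}\Wh)H_k\qquad(j>0).
\end{equation}
Let $(p_w)$ be a homogeneous basis of $\Sym\ft$ over the Weyl group invariants, containing $1$. By induction on the order, the operators $t^\mu p_wH^\beta$ form a basis of $D(T)$, and their Kazhdan symbols form a basis of $\CC[\mathrm T^*T]$. So each $\F_jD(T)$ is spanned by a subset of this basis.

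\begin{proposition}\label{prop:finite}
The $(\CC[\A],\Zg)$-bimodule $\Wh$ is finitely generated. There is $C_0\geq0$ such that, for every $j$,
\begin{equation}\label{eq:division}
\F_j\Wh=\sum_{\beta:\ j+d(\beta)\ge-C_0}\tau^\beta\,\F_{j+d(\beta)}\Wh .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:finite}, finitely many elements of $\Wh$ generate a sub-bimodule $\Wh'$ such that $\Wh=\Wh'+\F_j\Wh$ for all $j$. For large $k$, this sub-bimodule lies in $\mathcal N=\bigoplus_w\Delta^{-k}\CC[\A]p_w\Zg$. Both $\mathcal N$ and $\F_jD(T)$ are spanned by subsets of the basis above, and hence
\[ \Wh\subset\bigcap_j\bigl(\mathcal N+\F_jD(T)\bigr)=\mathcal N . \]
The Rees module of $\mathcal N$ has finite rank over the Rees algebra of $\CC[\A]\otimes\Zg$, which is a polynomial ring. So the Rees module of $\Wh$ has finitely many homogeneous generators. Take $-C_0$ to be a lower bound for their degrees.
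\end{proof}

\subsection{Adjoints}
\begin{lemma}\label{lem:adjoint}
The subalgebra $\Wh\subset D(T)$ is stable under $*$. For $P\in\Wh$ there is $P'\in D(G)$ such that $P\phi_f=\phi_{P'f}$ for all test functions $f$.
\end{lemma}
\begin{proof}
Write $D=D(G)$. The principal symbols of $\fn^\psi$ cut out $\{(x,g):x\in\fb\cap\Ad(g^{-1})\fb\}$, which has codimension $2\ell$ by the Bruhat decomposition. So the Chevalley--Eilenberg complex resolves $D/D\fn^\psi$, and $\operatorname{Ext}_D^{2\ell}(D/D\fn^\psi,D)=D/\fn^\psi D$.

As an endomorphism of $D/D\fn^\psi$, the element $P$ acts on this Ext group. The action is left multiplication by some $P'\in D$ with $P'\fn^\psi\subset\fn^\psi D$. On the open cell $N\times T\times N$ the first endomorphism is right multiplication by $\Delta^{-1}P\Delta\in D(T)$. Therefore $P'\equiv\Delta^{-1}P\Delta$ modulo $\fn^\psi D$ there. Integration over $N(\R)\times N(\R)$ gives the second assertion. Since the characters are unitary, $\fn^\psi$ is stable under the adjoint on $G(\R)$. So $(P')^*$ defines an element of $\Wh$, and its image in $D(T)$ is $P^*$.
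\end{proof}

\subsection{Levi charts}\label{sec:levi}
Let $J\subset I$ be stable and let $L$ be the corresponding Levi subgroup. Denote its derived group by $G_J$, its connected center by $S$, and the unipotent radicals of the two standard opposite parabolics by $U^\pm$. Objects attached to the simply connected group $G_J$ carry the index $J$. We have
\[ \{g:\Delta_i(g)\ne0\text{ for all }i\notin J\}=\dot w_0U^-LU^+,\qquad \dot w_0U^-\dot w_0^{-1}\subset N . \]
Fix $t_0\in T(\R)$. Pull-back by $(g,z)\mapsto\dot w_0\dot w_J^{-1}gzt_0$ turns bi-Whittaker distributions into distributions on $G_J(\R)\times S(\R)$ that are bi-Whittaker in $g$. The new pair of characters depends only on $(\alpha_j(t_0))_{j\in J}$.

On tori this map is $(s,z)\mapsto szt_0$. It extends to a finite \'etale map from $\A_J\times S$ onto $\{a_i\ne0\text{ for }i\notin J\}\subset\A$, given by
\[ \Delta_j=\Delta_j^J(s)\,\omega_j(zt_0)\quad(j\in J),\qquad\Delta_i=\omega_i(zt_0)\quad(i\notin J). \]
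We call it a \emph{Levi chart}. Finitely many choices of $t_0$ suffice to cover all real points of the image. Localization commutes with Hamiltonian reduction, and the reduction removes the factors $U^\pm$. So in a Levi chart
\begin{equation}\label{eq:levi}
\Wh\subset\Wh_J\otimes D(S)=\CC[S]\cdot\Wh .
\end{equation}
Since the filtrations are induced from the tori, this is compatible with them when a character $\mu$ of $S$ is given degree $-\pair{\mu,2\check\rho-2\check\rho_J}$. The classical counterpart is an \'etale map $\fZ_J\times\mathrm T^*S\to\fZ$.

\subsection{An Euler identity}
For $P\in\F_j\Wh$ and $\chi\in C^\infty(\A(\R))$, Leibniz's rule gives the finite expansion
\begin{equation}\label{eq:leibniz}
P\chi=\sum_\beta\frac{\partial^\beta\chi}{\beta!}P^{(\beta)},\qquad P^{(\beta)}\in\F_{j-|\beta|-d(\beta)}\Wh ,
\end{equation}
where $P^{(\beta)}$ is an iterated commutator of $P$ with the $\Delta_i$. It holds on functions on $T(\R)$ and on bi-Whittaker distributions.

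Let $\cE$ be the span of the families of operators
\[ E_\eta=\chi_\eta\,\eta^jP\qquad\bigl(\eta>0,\ \chi\in C_c^\infty(\A(\R)),\ P\in\F_j\Wh\bigr). \]
The \emph{symbol} of such a family is $\chi\cdot(\gr_jP)|_\Lambda$. Let $\cE^\circ$ be the span of those with $0\notin\operatorname{supp}\chi$. By \eqref{eq:leibniz}, both are $*$-algebras. They are stable under $\eta\partial_\eta$ and under multiplication by $\eta$ and by $\eta^jP$, and $[\eta^jP,\cE]\subset\eta\cE$.

\begin{lemma}\label{lem:euler}
For $E\in\cE$,
\[ (\eta\partial_\eta-\ell)E+\sum_km_k\bigl[\eta^{m_k}H_k,\ \eta^{-m_k}y_kE\bigr]\ \in\ \eta\cE+\sum_k\eta^{m_k+1}\cE H_k . \]
The same holds with $\cE^\circ$ in place of $\cE$.
\end{lemma}
\begin{proof}
Let $E=\chi_\eta\eta^jP$ and $\chi'=\sum d_ia_i\partial_i\chi$. Then $\eta\partial_\eta E=(j\chi-\chi')_\eta\eta^jP$. Modulo the right hand side, commutators may be replaced by Poisson brackets restricted to $\Lambda$. By \eqref{eq:classical} and \eqref{eq:leibniz}, the sum of commutators is then congruent to $(\ell\chi+\chi'-j\chi)_\eta\eta^jP$.
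\end{proof}

\begin{lemma}\label{lem:ode}
Let $V$ be a space of smooth functions on $(0,1]$, stable under $\Theta=\eta^{-1}(\eta\partial_\eta-\ell)$. Suppose that all its elements are $O(\eta^{-C})$, with the same $C\ge0$.
\begin{enumerate}
\item[(i)] Each $v\in V$ equals $c(v)\eta^\ell+O(\eta^{\ell+1})$ for some $c(v)\in\CC$.
\item[(ii)] There are $C'$ and $n$, depending only on $C$ and $\ell$, such that $\sup\eta^{-\ell}|v|\le C'\sum_{k\le n}\sup\eta^C|\Theta^kv|$.
\item[(iii)] If $c$ vanishes on $V$, then every $v\in V$ is $O(\eta^\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\partial_\eta(\eta^{-\ell}v)=\eta^{-\ell}\Theta v$. Suppose that all elements are $O(\eta^b)$. Integration gives $v=O(\eta^{b+1})$ if $b+1<\ell$, and $v=c(v)\eta^\ell+O(\eta^{b+1})$ if $b+1>\ell$. Start from a non-integral $b\le-C$ and iterate.
\end{proof}

\section{Square-integrability}\label{sec:L2}
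\subsection{Volumes}
We use two consequences of the rank one reduction of Gindikin and Karpelevich (see \cite[Chapter IV, \S6]{He84}). The integral of $e^{-(1+\delta)\rho(H(\bar n))}$ over $N^-(\R)$ converges for $\delta>0$, where $H$ is the Iwasawa projection. Moreover $H$ maps $N^-(\R)$ onto the cone spanned by the positive restricted coroots. In our notation, the first says that $|\Delta|^{\delta-1}$ is locally integrable on $G(\R)$. The second implies that each set $\{t\in T(\R):\sigma(t)\le R\}$ lies in the image under $\tau$ of a compact set.

Let $\Omega\subset G(\R)$ be compact. The first fact bounds the volume of $\Omega U\cap\tau^{-1}(tU)$ by $C_\delta|\Delta(t)|^{1-\delta}$, for a fixed compact neighborhood $U$ of $1$ in $T(\R)$. As $\tau$ commutes with right translation by $T$, it follows that $\tau_*(1_\Omega\,dg)\le C_\delta|\Delta|^{1-\delta}dt$. Let $0<c\le1$ and $1\le p<2/(2-c)$. By H\"older's inequality, for measurable $\Sigma\subset T(\R)$,
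\begin{equation}\label{eq:LpL2}
\int_{\Omega\cap\tau^{-1}\Sigma}|u|^p\,dg\le C\Bigl(\int_\Sigma|\phi_u|^2|\Delta|^{-c}dt\Bigr)^{p/2}
\end{equation}
whenever $\phi_u$ is a function. We shall also use, for $0<\theta<1$,
\begin{equation}\label{eq:interp}
\int_\Sigma|\phi|^2|\Delta|^{-\theta\delta}dt\le\Bigl(\int_\Sigma|\phi|^2dt\Bigr)^{1-\theta}\Bigl(\int_\Sigma|\phi|^2|\Delta|^{-\delta}dt\Bigr)^{\theta}.
\end{equation}

\subsection{Tame distributions}
Finiteness under $\Zg$ is not preserved by passage to Levi subgroups, so we use a weaker condition.

\begin{definition}
A bi-Whittaker distribution $u$ is \emph{tame} if, on each compact set, the distributions $Pu$ ($P\in\Wh$) have order bounded independently of $P$. Let $\cF$ be the span of the $\phi_u$ with $u$ tame and of the $\phi_f$ with $f\in C_c^\infty(G(\R))$.
\end{definition}

By Proposition \ref{prop:finite}, every $\Zg$-finite bi-Whittaker distribution is tame. By Lemma \ref{lem:adjoint} and \eqref{eq:leibniz}, $\cF$ is stable under $\Wh$ and $C^\infty(\A(\R))$. Supports of elements of $\cF$ are taken in $\A(\R)$.

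\begin{lemma}\label{lem:F}
Let $\phi\in\cF$.
\begin{enumerate}
\item[(i)] The function $\phi$ is smooth on $T(\R)$. For each $R$ there is $k$ such that $\Delta^kP\phi$ is bounded on $\{\sigma\le R\}$ for every $P\in\Wh$.
\item[(ii)] In a Levi chart, each function $\phi(\cdot,z)$ belongs to $\cF_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\phi_f$, part (i) follows from Lemma \ref{lem:adjoint} and the bound on $\tau_*(1_\Omega dg)$. Part (ii) follows by integrating $f$ over $U^-\times U^+$ first. This yields a test function on $G_J(\R)$ because $U^-G_Jzt_0U^+$ is closed in $G$.

Let $u$ be tame. For $\sigma(t)\le R$, choose $g$ in a fixed compact set with $\tau(g)=t$. The inverse of $(n_1,s,n_2)\mapsto n_1gsn_2$ is regular on the open cell, jointly with $g$. So its derivatives near $g$ are bounded by powers of $|\Delta(t)|^{-1}$. Hence, for test functions $\theta$ supported in $U$,
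\[ \Bigl|\int(P\phi_u)(ts)\theta(s)\,ds\Bigr|\le C_P|\Delta(t)|^{-k'}\|\theta\|_{C^{k'}}, \]
with $k'$ independent of $P\in\Wh$. Every element of $D(T)$ becomes an element of $\Wh$ after multiplication by a power of $\Delta$. Sobolev's lemma, which needs only a fixed number of derivatives, now gives (i).

By \eqref{eq:levi}, in a Levi chart the order of $Qu$ is locally bounded independently of $Q\in\Wh_J\otimes D(S)$. By Sobolev's lemma in $z$, the distribution $u$ is then a smooth family of tame distributions on $G_J(\R)$. This gives (ii).
\end{proof}

\subsection{The basic estimate}
\begin{theorem}\label{thm:L2}
\begin{enumerate}
\item[(i)] For each $R$ there is $R'$ with the following property. For each $k$ there are $\delta>0$, $C$ and a finite set $\Pi\subset\Wh$ such that
\[ \int_{\sigma\le R}|\phi|^2|\Delta|^{-\delta}dt\le C\sum_{P\in\Pi}\ \sup_{\sigma\le R'}|\Delta^kP\phi|^2\qquad(\phi\in\cF). \]
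\item[(ii)] Every tame distribution is a locally integrable function.
\item[(iii)] If $\phi,\phi'\in\cF$ and $\phi$ has compact support, then $\pair{P\phi,\phi'}=\pair{\phi,P^*\phi'}$ for all $P\in\Wh$.
\end{enumerate}
\end{theorem}
\begin{proof}
We argue by induction on $r$; for the trivial group there is nothing to prove. By a \emph{seminorm} we mean a finite sum of terms $\sup_{\sigma\le R'}|\Delta^kP\phi|$.

\emph{Step 1: away from the origin.} Assume $R\geq1$. Consider the part of $\{\eta\le\sigma\le2R\}$ where $\sigma=|\Delta_i|^{1/d_i}$. Let $J$ be the complement of $i$ and its conjugate, and use finitely many Levi charts. The torus $S$ has split rank one, so $z$ differs from $\sigma^{2\check\rho-2\check\rho_J}$ by a bounded factor. Consequently $\sigma_J(s)\le C\sigma$, and each character of $S$ is bounded by a power of $\eta^{-1}$. Since $d_j\ge d_j^J$, the points with such a $z$ and with $\sigma_J(s)$ bounded form a bounded subset of $\A(\R)$.

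Apply (i) for $G_J$ to $\phi(\cdot,z)$, rewrite the finitely many operators involved by \eqref{eq:levi}, and integrate over $z$. We obtain
\begin{equation}\label{eq:crude}
\int_{\eta\le\sigma\le2R}|\phi|^2|\Delta|^{-\delta}dt\le\eta^{-C}q(\phi)^2\qquad(0<\eta\le1),
\end{equation}
where $\delta$, $C$ and the seminorm $q$ do not depend on $\phi$. Also (iii) holds if $0\notin\operatorname{supp}\phi$. Indeed, after a partition of unity we may use (iii) for $G_J$ on each fiber and ordinary integration by parts in $z$.

\emph{Step 2: proof of \textup{(i)}.} Let $V$ be spanned by the functions $\eta\mapsto\pair{E_\eta\phi_1,\phi_2}$, where $\phi_1,\phi_2\in\Wh\phi$ and $E\in\cE^\circ$ has cutoffs supported in $\{\sigma\le2\}$. By \eqref{eq:division} and \eqref{eq:crude}, they are all $O(\eta^{-C-C_0})$. In Lemma \ref{lem:euler} we may move $H_k$ onto $\phi_1$ or $\phi_2$, by Step 1. Since $m_k\ge1$, this shows that $\Theta V\subset V$. Lemma \ref{lem:ode}(ii) gives
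\begin{equation}\label{eq:shell}
|\pair{E_\eta\phi_1,\phi_2}|\le\eta^\ell q'(\phi_1)q'(\phi_2),
\end{equation}
with a seminorm $q'$ depending on $E$. In particular the mass of $|\phi|^2$ on $\{\eta/2\le\sigma\le\eta\}$ is $O(\eta^\ell)$. Combine this with \eqref{eq:crude} by means of \eqref{eq:interp}, with $\theta$ small, and sum over dyadic $\eta$.

\emph{Step 3: proof of \textup{(ii)}.} Let $u$ be tame. By (i) and \eqref{eq:LpL2}, its restriction to the open cell is a locally integrable function on $G(\R)$. By induction and the proof of Lemma \ref{lem:F}(ii), $u$ equals this function off $\tau^{-1}(0)$.

Fix a test function $f$ and consider the functions $\pair{E_\eta u',f'}$ with $E\in\cE$, $u'\in\Wh u$ and $f'\in\Zg f$. By tameness and \eqref{eq:division}, they are $O(\eta^{-C})$ with a common $C$. By Lemma \ref{lem:euler}, their span is stable under $\Theta$. So $\pair{\chi_\eta u,f}\to0$. Taking $\chi=1$ near $0$, we get $u=\lim(1-\chi_\eta)u$, which proves (ii).

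\emph{Step 4: proof of \textup{(iii)} for $r\ge2$.} Let $P\in\F_j\Wh$ and let $\chi=1$ near $0$. By Step 1 and (i),
\[ \pair{P\phi,\phi'}-\pair{\phi,P^*\phi'}=\lim_{\eta\to0}\pair{[P,\chi_\eta]\phi,\phi'} . \]
Since $\eta^{j-1}[P,\chi_\eta]\in\cE^\circ$, the estimate \eqref{eq:shell} and polarization show that the limit is zero for $j\le\ell$. By \eqref{eq:gen}, $\Wh$ is generated by $\F_0\Wh$ and the $H_k$. If $r\geq2$ then $m_k+1\le\ell$, and we are done.

\emph{Step 5: the Casimir operator of $\mathrm{SL}_2(\R)$.} Write $g=\left(\begin{smallmatrix}a&b\\c&*\end{smallmatrix}\right)$, so that $\Delta=c$, and let the two characters have frequencies $\alpha,\beta\in\R^\times$. The remaining generator is $H=(c\partial_c)^2+4\alpha\beta c^{-2}$. Put $x=1/c$ and $w=|x|^{1/2}\phi$. Then
\[ w_{xx}+4\alpha\beta w=|x|^{-3/2}(H-\tfrac14)\phi . \]
By (i), the right hand side is integrable near $x=\pm\infty$. The quantity $\pair{H\phi,\phi'}-\pair{\phi,H\phi'}$ is the difference of the limits at $\pm\infty$ of the Wronskian of $w$ and $\overline{w'}$.

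If $\alpha\beta<0$, then $w$ and $w_x$ tend to zero, because $w$ has polynomial growth. Suppose $4\alpha\beta=\varkappa^2>0$. Then $w=A_\pm e^{i\varkappa x}+B_\pm e^{-i\varkappa x}+o(1)$ at $\pm\infty$, and this can be differentiated. The difference of Wronskians is a multiple of the non-degenerate Hermitian form $|A_+|^2-|A_-|^2-|B_+|^2+|B_-|^2$ on $\CC^4$. For small $c$ we have, up to a constant,
\[ \phi_f=\iint f(g)\,e^{-i\beta b/a}\,e^{-ix(\alpha a+\beta/a)}\,\frac{da\,db}{|a|}. \]
The phase has two non-degenerate critical points, with values $\pm\varkappa$. By stationary phase, the boundary values of the $\phi_f$ fill a plane $A_+=\zeta A_-$, $B_+=\bar\zeta B_-$ with $\zeta=\pm i$. This plane is its own orthogonal complement. For tame $u$, part (ii) gives $\pair{H\phi_u,\phi_f}=\pair{Hu,f}=\pair{u,Hf}=\pair{\phi_u,H\phi_f}$. So the boundary values of $\phi_u$ lie in the same plane, and (iii) follows.
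\end{proof}

\section{The limit formula}\label{sec:limit}
In this section the two characters are equal. The involution $*$ then induces on $\CC[\fZ]$ the complex conjugation of the real variety $\fZ$, as one checks on $\mathrm T^*T$. We have $\Lambda(\R)=Z_G(\R)\times\exp\fg_\e(\R)$.

\subsection{Identification of the limit}
\begin{theorem}\label{thm:limit}
There are linear forms $L_z$ on $\cF$, for $z\in Z_G(\R)$, such that for $\phi,\phi'\in\cF$ and $E\in\cE$ with symbol $a$,
\[ \pair{E_\eta\phi,\phi'}=\eta^\ell\sum_zL_z(\phi)\overline{L_z(\phi')}\int_{\fg_\e(\R)}a(z\exp y)\,dy+O(\eta^{\ell+1}). \]
If some $L_z(\phi)$ is nonzero, there are a compact set $U\subset T(\R)$ and $c>0$ such that $\int_{\eta\cdot U}|\phi|\,dt\ge c\eta^{\ell/2}$ for all small $\eta$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:L2}, the argument of Step 2 above now applies to all of $\cE$. So $\pair{E_\eta\phi,\phi'}=\mu(E)\eta^\ell+O(\eta^{\ell+1})$ for a linear form $\mu$. This form kills $\eta\cE$ and $\eta^{m_k+1}\cE H_k$. It therefore defines a linear form on the algebra of symbols $C_c^\infty(\A(\R))\otimes_{\CC[\A]}\CC[\Lambda]$. It also kills $[\eta^{m_k}H_k,E]$, whose symbol is $\{h_k,a\}$.

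Take $\phi=\phi'$, so that $\mu(a^*a)\ge0$. By polarization, $\chi\mapsto\mu(\chi b)$ is a measure on $\A(\R)$ for each $b\in\CC[\Lambda]$. By Cauchy--Schwarz it is absolutely continuous with respect to the one for $b=1$. At almost every point of $\A(\R)$, the densities form a positive functional on the coordinate ring of the fiber of $\Lambda\to\A$. That ring is finite-dimensional by Lemma \ref{lem:finite}, so the functional is a non-negative combination of evaluations at real points. Thus $\mu$ is a Radon measure on $\Lambda(\R)$. Symbols are $C^1$-dense among test functions, by Weierstrass's theorem, so $\mu$ is invariant under the translations generated by the $\{h_k,\cdot\}$. Polarizing again, we obtain the formula with a positive semi-definite Hermitian form $\beta_z(\phi,\phi')$ in place of $L_z(\phi)\overline{L_z(\phi')}$.

It remains to see that $\beta_z$ has rank at most one. Choose a small ball $U\subset T(\R)$ over which $\Lambda\to\A$ is \'etale. The sheets over $U$ are graphs of exact forms $d\varphi_\nu$, since $\Lambda$ is Lagrangian. We may choose $U$ so that each sheet either is real or has no real point, and so that some real sheet lies in the component of $z$. On real sheets we take $\varphi_\nu$ purely imaginary.

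Put $\phi^\eta(t)=\eta^{-\ell/2}\phi(\eta\cdot t)$ and define functions $b_\nu$ on $U$ by the invertible linear system
\[ \eta^{\deg p_w}p_w\phi^\eta=\sum_\nu p_w(d\varphi_\nu)\,b_\nu . \]
In particular $\phi^\eta=\sum b_\nu$. For $P\in\F_jD(T)$, the functions $\eta^j(P\phi)^\eta$ are bounded in $L^2(U)$ by what has been proved. Let $\xi\in\ft$ and expand $\xi p_w$ in the basis $t^\mu p_{w'}H^\beta$. Terms of lower degree and terms with $\beta\ne0$ contribute $O(\eta)$. The others give the matrix of multiplication by $\xi$ on $\Lambda$. Therefore
\[ (\eta\xi-\xi\varphi_\nu)\,b_\nu=O(\eta)\quad\text{in }L^2(U). \]
On a real sheet, $e^{-\varphi_\nu/\eta}b_\nu$ is thus bounded in the Sobolev space $H^1(U)$, and hence precompact in $L^2(U)$.

For $\theta\in C_c^\infty(U)$ we have $\theta b_\nu=(E_\eta\phi)^\eta$, where $E\in\cE$ has symbol $\theta$ on the sheet $\nu$ and zero on the others. Take a real sheet in the component of $z$. Along a subsequence, let $v$ and $v'$ be the limits of $e^{-\varphi_\nu/\eta}b_\nu$ for $\phi$ and for $\phi'$. The formula already proved gives $v\overline{v'}\,dt=\beta_z(\phi,\phi')\,dy$, and similarly for $|v|^2$ and $|v'|^2$. Hence $|\beta_z(\phi,\phi')|^2=\beta_z(\phi,\phi)\beta_z(\phi',\phi')$, as required.

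The same formula gives $\theta b_\nu\to0$ in $L^2$ on the sheets that are not real. So $|\theta\phi^\eta|^2$ is uniformly integrable as $\eta\to0$. If $L_z(\phi)\ne0$ and $\theta\neq0$, its integral is bounded below, and therefore so is that of $|\theta\phi^\eta|$.
\end{proof}

\subsection{Sharp regularity}
For $\pi$ irreducible, unitary and generic, let $\lambda\neq0$ be a distribution vector on which $N(\R)$ acts by $\Psi$. Then $B_\pi(g)=\pair{\pi(g)\lambda,\lambda}$, and this is an eigendistribution of $\Zg$.

\begin{theorem}\label{thm:sharp}
If $u$ is tame, then $(\sigma\circ\tau)^{-s}u$ is locally integrable for all $s<\ell/2$. For $\pi$ as above, some $L_z(\phi_{B_\pi})$ is nonzero, $(\sigma\circ\tau)^{-\ell/2}B_\pi\notin L^1_{\mathrm{loc}}$, and $B_\pi\notin L^{p_G}_{\mathrm{loc}}$.
\end{theorem}
\begin{proof}
Combining \eqref{eq:LpL2}, \eqref{eq:interp} and Theorem \ref{thm:L2}(i), we have for compact $\Omega$ and $0<\theta<1$
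\begin{equation}\label{eq:L1}
\int_{\Omega\cap\{\sigma\circ\tau\le\eta\}}|u|\,dg\le C_\theta\Bigl(\int_{\sigma\le\eta}|\phi_u|^2dt\Bigr)^{(1-\theta)/2}\qquad(\eta\le1).
\end{equation}
The integral on the right is $O(\eta^\ell)$. Summing over dyadic $\eta$ gives the first assertion.

Let $u=B_\pi$ and suppose that all $L_z(\phi_u)$ vanish. As $u$ is an eigendistribution, the functions $\pair{E_\eta\phi_u,\phi_u}$ form a $\Theta$-stable space. By Lemma \ref{lem:ode}(iii), both sides of \eqref{eq:L1} are then $O(\eta^\infty)$. Let $f_\epsilon$ be a standard approximate identity of radius $\epsilon$. The function $f_\epsilon^**f_\epsilon$ is $O(\epsilon^{-\dim G})$, and on its support $\sigma\circ\tau$ is bounded by a positive power of $\epsilon$. Hence
\[ \|\pi(f_\epsilon)\lambda\|^2=\int u\cdot(f_\epsilon^**f_\epsilon)\,dg\longrightarrow0 . \]
But $\pi(f_\epsilon)\lambda$ converges to $\lambda\neq0$ as a distribution vector. This is a contradiction.

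Now take $U$ as in Theorem \ref{thm:limit}. Use the coordinates $\bar ntn\in N^-TN$, in which $\tau(\bar ntn)=\tau(\bar n)t$. The dilation of $N^-$ whose weights are the heights of the roots has Jacobian $\eta^d$, and $\tau$ intertwines it with the dilation of $\A$. So for a large enough compact set $\Omega$, the density of $\tau_*(1_\Omega dg)$ is at least $c\eta^d$ on $\eta\cdot U$, for all $\eta\le1$. As $|\Delta|\asymp\eta^d$ there, we get for $p\ge1$ and small $\eta$
\[ \int_{\Omega\cap\tau^{-1}(\eta\cdot U)}|u|^p\,dg\ge c'\eta^{\,d(1-p)+p\ell/2}. \]
The exponent is $\ell/2$ for $p=1$ and zero for $p=p_G$. Summing over a geometric sequence of $\eta$ for which the sets $\eta\cdot U$ are disjoint proves both divergence statements.
\end{proof}

\section{The optimal exponent}\label{sec:Lp}
From now on the components of $I$ have type $A$, $B$, $C$ or $G_2$. The same is then true of every subset. For connected $K\subset I$ put $c_K=\ell_K/d_K$. For $J\subset I$ and real numbers $\lambda_j$ put
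\[ g_J(\lambda)=\sum_{K}c_K\sum_{j\in K}\lambda_j , \]
where $K$ runs over the components of $J$.

\subsection{Transversality}
Let $J'\subset J$, and let $\fZ'=\fZ_{J'}\times\mathrm T^*S\to\fZ_J$ be a Levi chart for $G_J$. By Lemma \ref{lem:section}, the locus where $\Delta_j=0$ for all $j\in J'$ is $Z_{G_{J'}}\times\fc_{J'}\times\mathrm T^*S$. Call it the \emph{stratum}.

\begin{definition}
A union $J_1$ of components of $J'$ is \emph{transverse} if, at every point of the stratum where $\kappa_J=0$, the differential of $\kappa_J$ is injective along the factor $\fc_{J_1}$.
\end{definition}

\begin{lemma}\label{lem:transverse}
Let $J'\subset J$ be stable, and let $\lambda\in\R_{\ge0}^J$ be conjugation invariant and supported on $J'$. There is a stable transverse $J_1\subset J'$ with $g_{J_1}(\lambda)\ge g_J(\lambda)$.
\end{lemma}
\begin{proof}
We treat each component of $J$ separately, making conjugate choices in conjugate components. So let $J$ be connected; we may assume $J'\ne J$. Put $w_K=3/c_K$. This number is $n+1$ in type $A_{n-1}$, it is $2n+\frac32-\frac1{2n}$ in types $B_n$ and $C_n$, and it is $8$ in type $G_2$. It suffices to partition $J'$ into transverse sets $J_a$, stable if $J$ is, such that
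\begin{equation}\label{eq:cost}
\sum_a\ \max_{K\text{ component of }J_a}w_K\le w_J .
\end{equation}
Indeed, a weighted average of the $g_{J_a}(\lambda)$ is then at least $g_J(\lambda)$.

In type $G_2$ the set $J'$ has at most one element. By \eqref{eq:toda}, the quadratic invariant restricts on the stratum to a nonzero multiple of that of $G_{J'}$ plus a function on $\mathrm T^*S$. So $J'$ is transverse, and \eqref{eq:cost} is clear.

In the other types the matrix \eqref{eq:toda} is tridiagonal in the vector representation, say of size $M$. After rescaling the weights $t_i$ by constants, its characteristic polynomial $P(x)$ is the upper left entry of
\[ \prod_{i=1}^M\begin{pmatrix}x-p_i&-t_i^{-1}\\t_i&0\end{pmatrix}. \]
The Levi subgroup divides this product into blocks, of sizes $n_a$ and with characteristic polynomials $P_a$.

Consider one such block for $\mathrm{SL}_n$. Its lower left entry is $-t_1\,\partial P_a/\partial p_1$. This is a linear combination of $\{P_a,\Delta_1\}$ and $\Delta_1\partial_xP_a$, so it is regular on $\fZ_{\mathrm{SL}_n}$, and its coefficient of $x^k$ has degree $-k$. The same holds for the upper right entry. The lower right entry is then regular too, as the determinant is $1$ and $P_a$ is monic. These facts pull back to an orthogonal or symplectic block along the graded map to $\fZ_{\mathrm{SL}_n}$ given by the vector representation. On the stratum the two off-diagonal entries are therefore independent of $x$ and constant along $\fc_{J'}$, and the lower right entry vanishes. So there $P$ is the continuant defined by
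\[ P_{\le a}=P_aP_{\le a-1}-q_{a-1}P_{\le a-2}, \]
with nonzero $q_a$ that are constant along $\fc_{J'}$. (These are the relations in the quantum cohomology of a partial flag variety \cite{AS95}.) Write $P_{<a}$ and $P_{>a}$ for the continuants of the blocks before and after $a$. A tangent vector along $\fc_{J'}$ is determined by the variations $v_a$ of the $P_a$, which have degree at most $n_a-2$. It changes $P$ by $\sum v_aP_{<a}P_{>a}$.

We claim that if $P=x^M$, a nonzero variation of at most two blocks changes $P$. For one block this is clear. Otherwise suppose that $a<b$ and
\[ Q:=v_aP_{<a}P_{>a}=-v_bP_{<b}P_{>b}\ne0 . \]
By Euler's identity for continuants, $P$ divides $P_{<b}P_{>a}-qP_{<a}P_{>b}$, where $q=q_a\cdots q_{b-1}$. Let $k<M$ be the order of $P_{<a}P_{>b}$ at $0$. Then $P_{<b}P_{>a}$ also has order $k$, and the non-constant function $f=P_{<b}P_{>a}/(P_{<a}P_{>b})$ satisfies $f=q+O(x^{M-k})$. So $f'/f$ vanishes to order at least $M-k-1$ at $0$. On the other hand, $\deg Q\le M-2$, and $x^k$ divides $Q$ because the product of the four continuants divides $Q^2$. Every zero or pole of $f$ in $\CC$ is a nonzero root of $Q$, so there are at most $M-k-2$ of them. The numerator of $f'/f$ thus has degree at most $M-k-3$, a contradiction. (This use of the logarithmic derivative is familiar from the Mason--Stothers theorem.)

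In type $A$, list the blocks in decreasing size and pair consecutive ones. If conjugation reverses the diagram, pair each block with its mirror image instead. A pair contributes to \eqref{eq:cost} at most the sum of its two sizes, and at most one block is unpaired. The total is at most $M+1=w_J$.

In types $B_n$ and $C_n$ each component of $J'$ affects at most two blocks, so we take the components separately. Let $m$ be the rank of the orthogonal or symplectic factor. The other factors contribute at most $2(n-m)$, and that factor contributes at most $w_J-2(n-m)$.
\end{proof}

\subsection{Frames}
To handle several scales at once we work with sequences. Fix a sequence $\epsilon\to0$ of positive numbers and a free ultrafilter on its index set. Indices are suppressed, and all equalities, inequalities and limits are understood along the ultrafilter. Write $x\preccurlyeq y$ if $|x|\le\epsilon^{-\delta}y$ for every $\delta>0$. The complex sequences $x\preccurlyeq1$ form a valuation ring $\OO$. Its maximal ideal is $\fm=\bigcup_{\delta>0}\epsilon^\delta\OO$, and its residue field $\Bbbk\supset\CC$ is algebraically closed.

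For a sequence $0<\hbar\le1$, let $\cR_J(\hbar)$ be the $\OO$-span of the $\hbar^jP$ with $P\in\F_j\Wh_J$. Let $\cR_J^-(\hbar)$ be the span of those with $j\le0$.

\begin{definition}
A \emph{frame} consists of:
\begin{itemize}
\item a stable set $J\neq\varnothing$ and a sequence $\hbar$ with $\epsilon^C\le\hbar\le1$ for some $C$;
\item a sequence of identifications of open subsets of $\A(\R)$ with products $\A_J(\R)\times Y$, obtained by composing Levi charts, such that the characters for $G_J$ are constant;
\item a finitely generated $*$-algebra $\cB$ over $\OO$ of sequences of operators in the variable $Y$, each term of which lies in the algebra generated by $\Wh$ and the smooth functions on the open subset;
\item an element $W_k\in\cR_J(\hbar)\cB$ for each generator $H_k$ of $\mathcal Z(\fg_J)$.
\end{itemize}
It is \emph{normal} if all $W_k\in\cR_J^-(\hbar)\cB$. It is \emph{semiclassical} if $\hbar\in\fm$ and all $W_k\in\fm\cR_J(\hbar)\cB$.
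\end{definition}

Within a frame, $H_k$, $m_k$, $\Delta_j$, $d_j$, $\sigma$ and $\cE$ refer to $G_J$. Put
\[ X_k=\hbar^{m_k}H_k-\hbar^{-1}W_k . \]
These operators take the place of the center of the enveloping algebra. For $0<\gamma\le1$ let $\cA_\gamma$ be generated by $\cR_J(\hbar)$, $\cB$, the $\gamma X_k$ and the $\gamma X_k^*$.

Consider a sequence $\phi$ of elements of $\cF$, each compactly supported in the corresponding open subset. We call it \emph{bounded} for an algebra $\cA$ if $\|a\phi\|_{L^2}\preccurlyeq1$ for all $a\in\cA$. By Theorem \ref{thm:L2}(iii), all our operators may be moved across the inner product on such sequences.

A sequence $t$ in $T_J(\R)$ has \emph{exponents} $\lambda\in\R_{\ge0}^J$ if $|\Delta_j(t)|=\hbar^{d_j}\epsilon^{\lambda_j+o(1)}$. For a fixed compact set $U\subset T_J(\R)$, we write $\|\phi\|_{tU}$ for the $L^2$ norm on $tU\times Y$.

\begin{lemma}\label{lem:dilate}
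In a normal frame, let $\phi$ be bounded for $\cA_\gamma$. Let $\eta=\epsilon^{\vartheta+o(1)}\le\gamma$ with $\vartheta>0$, and let $\chi\in C_c^\infty(\A_J(\R))$. Replacing $\hbar$ and $W_k$ by $\hbar\eta$ and $\eta^{m_k+1}W_k$ gives a semiclassical frame, in which $\gamma^C\eta^{-\ell_J/2}\chi_{\hbar\eta}\phi$ is bounded for $\cA_1$. The constant $C$ depends only on $J$.
\end{lemma}
\begin{proof}
The new frame is semiclassical because $\cR_J^-(\hbar)\subset\cR_J(\hbar\eta)$. Its operators $X_k$ are $\eta^{m_k}$ times the old ones.

For the moment let $\eta$ vary in $(0,\gamma]$. Let $V$ be the $\OO[\eta]$-span of the functions $\pair{E_{\hbar\eta}\phi_1,\phi_2}$ with $E\in\cE$ and $\phi_1,\phi_2\in\cA_\gamma\phi$. By \eqref{eq:division}, each element of $V$ is bounded by $\eta^{-C_0}$ times an element of $\OO$. Apply Lemma \ref{lem:euler} at the scale $\hbar\eta$, and substitute
\[ (\hbar\eta)^{m_k}H_k=\eta^{m_k}X_k+\eta^{m_k}\hbar^{-1}W_k . \]
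A commutator with the first term contributes an element of $\eta\gamma^{-1}V$, on moving $\gamma X_k$ onto $\phi_1$ or $\phi_2$. By normality, $[W_k,E_{\hbar\eta}]$ lies in $\hbar\eta\,\OO[\eta]\,\cE_{\hbar\eta}\cB$. So a commutator with the second term contributes an element of $\eta V$. The error terms in Lemma \ref{lem:euler} also lie in $\eta V$, since $\hbar^{m_k+1}H_k\in\cA_\gamma$.

Thus $(\eta\partial_\eta-\ell_J)V\subset(\eta/\gamma)V$. Lemma \ref{lem:ode}(ii), in the variable $\eta/\gamma$, shows that every element of $V$ is $\preccurlyeq\gamma^{-C_0-\ell_J}\eta^{\ell_J}$. In particular this bounds $\|E_{\hbar\eta}\phi_1\|^2=\pair{(E^*E)_{\hbar\eta}\phi_1,\phi_1}$. The same commutation relations show that the $\OO$-span of the $E_{\hbar\eta}\phi_1$ is stable under the new algebra $\cA_1$.
\end{proof}

\subsection{A normal form}
\begin{lemma}\label{lem:normal}
In a semiclassical frame, let $\phi$ be bounded for $\cA_1$. Let $t$ have exponents $\lambda$ and satisfy $\sigma(t)=\hbar$. Put $J'=\{j:\lambda_j>0\}$, and let $J_1\subset J'$ be nonempty, stable and transverse. Let $\gamma=\epsilon^\theta$ with $\theta>0$ so small that $\hbar/\gamma\in\fm$.

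Then there are a normal frame with data $J_1$ and $\hbar$, a sequence $\phi_1$ bounded for its algebra $\cA_\gamma$, a sequence $t_1$ with exponents $(\lambda_j)_{j\in J_1}$, and a compact set $U_1$, such that
\[ \|\phi\|_{tU}\le C\gamma^{-r}\|\phi_1\|_{t_1U_1}+O(\epsilon^\infty). \]
\end{lemma}
\begin{proof}
Write $\hat\Delta_j=\hbar^{-d_j}\Delta_j$ and $\hat H_k=\hbar^{m_k+1}H_k$.

\emph{Step 1: localization in $\A_J$.} The $\hat\Delta_j$ are bounded on $tU$. Take a partition of unity on $tU$ by $O(\gamma^{-r})$ functions of the form $\chi((\hat\Delta_j-a_j)_j/\gamma)$, with $\chi$ fixed and $a\in\A_J(\R)$. Multiply $\phi$ by the one giving the largest norm on $tU$, and call the result $\phi_0$. Then $a_j\in\fm$ for $j\in J'$, and $a_i\in\OO^\times$ for $i\notin J'$.

Choose a Levi chart for $J'\subset J$ with $\omega_i(t_0)=\hbar^{d_i}a_i$ for $i\notin J'$. After multiplying $t_0$ by an element of $T_{J'}(\R)$, the numbers $\alpha_j(t_0)$ for $j\in J'$ lie in a fixed finite set, so they are constant along the ultrafilter. On the support of $\phi_0$ we may take $z\to1$ in $S(\R)$. Moreover, every character takes a value in $\OO^\times$ on $t_0\hbar^{-(2\check\rho_J-2\check\rho_{J'})}$. Hence $tU\cap\operatorname{supp}\phi_0$ projects into a set $t_1U_1\subset T_{J_1}(\R)$ as in the statement.

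Let $\cC_0$ be generated by $\cR_{J'}(\hbar)$, the characters of $S$ and $\hbar\operatorname{Lie}S$. Put $\cC=\cC_0\cB$. By \eqref{eq:levi}, $\cC_0=\CC[S]\cdot\cR_J(\hbar)$, and we have $[\cC_0,\cC]\subset\hbar\,\cC$. Let $\cA$ be the $*$-algebra generated by
\[ \cC,\qquad\gamma X_k,\qquad\gamma X_k^*,\qquad\gamma^{-1}(\hat\Delta_j-a_j). \]
Then $\phi_0$ is bounded for $\cA$. Indeed, consider the products $\chi'\cdot b\phi$ with $b\in\cA_1$, where $\chi'$ is a sequence of functions of $(\hat\Delta_j-a_j)_j/\gamma$, supported in $\operatorname{supp}\chi$ and with all $C^k$ norms in $\OO$. By \eqref{eq:leibniz} and $\hbar\le\gamma$, their span is stable under $\cA$. Note also that, for some $\delta>0$,
\begin{equation}\label{eq:small}
[\cC_0,\cA]\subset\epsilon^\delta\cA,\qquad\hat\Delta_j-a_j\in\epsilon^\delta\cA,\qquad\hat H_k=(\hbar/\gamma)\gamma X_k+W_k\in\epsilon^\delta\cA .
\end{equation}

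\emph{Step 2: localization in $\fZ'$.} There is a surjection $\Bbbk[\fZ']\to\cC_0/\fm\cC_0$. Up to translation by a point of $S(\Bbbk)$, the elements $\hat H_k$ and $\hat\Delta_j$ correspond to $h_k$ and $\Delta_j$. By Lemma \ref{lem:finite}, the equations $\hat H_k=0$ and $\hat\Delta_j=a_j$ define a finite $\Bbbk$-scheme $\Xi$, whose points lie on the stratum. For $x\in\Xi$, lift the idempotent of $x$ to $e_x\in\cC_0$.

By \eqref{eq:small}, $e_x$ is idempotent modulo $\epsilon^\delta\cA$, after decreasing $\delta$. By Hensel's lemma it is congruent to an idempotent $\hat e_x$ of the $\epsilon$-adic completion $\hat\cA$. The derivation $\operatorname{ad}\hat e_x$ maps $\hat\cA$ into $\epsilon^\delta\hat\cA$ and is equal to its own cube, so it vanishes. Thus the $\hat e_x$ are central. It follows that they are orthogonal, that their sum is $1$, and that $\hat e_x^*=\hat e_{\bar x}$.

Call a sequence $\phi'$ negligible if $\|b\phi'\|=O(\epsilon^\infty)$ for all $b\in\cA$. The algebra $\hat\cA$ acts on $\cA$-bounded sequences modulo negligible ones: one truncates a series at an order that tends to infinity slowly enough. Such an order exists because $\cA$ is spanned over $\OO$ by countably many words. If $x\ne\bar x$, then $\hat e_x^*\hat e_x=0$, so $\hat e_x\phi_0$ is negligible. Among the points with $x=\bar x$, choose one for which $\phi_1=\hat e_x\phi_0$ has the largest norm on $t_1U_1$. If there is no such point, take $\phi_1=0$. The asserted inequality holds.

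\emph{Step 3: solving for the center of $\mathcal U\fg_{J_1}$.} Let $\cB_1$ be generated by $\cB$, $\cR_{J'\smallsetminus J_1}(\hbar)$, the characters of $S$ and $\hbar\operatorname{Lie}S$. Put $\cC'=\cR_{J_1}^-(\hbar)\cB_1$. Let $\nu_k\in\cR_{J_1}(\hbar)$ be the analogues of the $\hat H_k$ for $G_{J_1}$. By \eqref{eq:gen}, $\cC$ is generated by $\cC'$ and the $\nu_k$. Denote by a bar the images in the ring $\hat e_x\hat\cA/(\hbar/\gamma)\hat e_x\hat\cA$. In this ring $\hat H_k=W_k$, and $e_x$ is unipotent.

By transversality and Lemma \ref{lem:section}, the differentials of the $h_k$, of the functions of negative degree on $\fZ_{J_1}$, and of the functions on the other factors of $\fZ'$ span the cotangent space at $x$. Hence the last two families generate the Artinian local ring of $\Xi$ at $x$. So for suitable $b_k\in\cC'$,
\[ e_x(\nu_k-b_k)\in\sum_{k'}\cC_0\hat H_{k'}+\sum_j\cC_0(\hat\Delta_j-a_j)+\fm\cC_0 . \]
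Let $\mathfrak a$ be the ideal of $\bar\cC'$ generated by $\epsilon^\delta$, for small $\delta$, and by the $\hat\Delta_j-a_j$. These generators are nilpotent and central in $\bar\cC$. Since $W_k\in\fm\cC$, we obtain $\bar\cC=\bar\cC'+\mathfrak a\bar\cC$. Iterating gives $\bar\cC=\bar\cC'$.

There are therefore $W_k'\in\cC'$ with $\hat e_x(\nu_k-W'_k)\in(\hbar/\gamma)\hat\cA$. Together with $\cB_1$ they define a normal frame. Its operators $\gamma X_k'=(\gamma/\hbar)(\nu_k-W_k')$ preserve $\hat e_x\hat\cA\phi_0$. So do their adjoints, since $\hat e_x$ is central and self-adjoint. Hence $\phi_1$ is bounded for the algebra $\cA_\gamma$ of this frame.
\end{proof}

\subsection{Conclusion}
\begin{proposition}\label{prop:descent}
In a semiclassical frame, let $\phi$ be bounded for $\cA_1$, and let $t$ have exponents $\lambda$ and satisfy $\sigma(t)=\hbar$. Then $\|\phi\|_{tU}^2\preccurlyeq\epsilon^{g_J(\lambda)}$ for every compact $U$.
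\end{proposition}
\begin{proof}
We use induction on $|J|$. If $\lambda=0$ there is nothing to prove. Otherwise $J'=\{j:\lambda_j>0\}$ is a nonempty proper subset of $J$. Choose $J_1$ by Lemma \ref{lem:transverse}, and apply Lemma \ref{lem:normal} with $\gamma=\epsilon^\theta$. Put $\eta=\sigma_{J_1}(t_1)/\hbar$. Then $\eta=\epsilon^{\vartheta+o(1)}$, where $\vartheta=\min_{j\in J_1}\lambda_j/d_j^{J_1}$ is positive and independent of $\theta$.

For $\theta<\vartheta$, apply Lemma \ref{lem:dilate} with $\chi_{\hbar\eta}=1$ on $t_1U_1$. In the resulting frame, $t_1$ has exponents $\lambda'_j=\lambda_j-\vartheta d_j^{J_1}$. The induction hypothesis gives
\[ \|\phi\|_{tU}^2\preccurlyeq\epsilon^{-2(C+r)\theta}\,\epsilon^{\vartheta\ell_{J_1}+g_{J_1}(\lambda')} . \]
By the definition of $c_K$ we have $\vartheta\ell_{J_1}+g_{J_1}(\lambda')=g_{J_1}(\lambda)\ge g_J(\lambda)$. Let $\theta\to0$.
\end{proof}

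\begin{theorem}\label{thm:Lp}
Let $G$ be almost simple over $\R$, with factors of type $A$, $B$, $C$ or $G_2$ over $\CC$. For $\phi\in\cF$, $R>0$ and $c<\ell/d$,
\[ \int_{\sigma\le R}|\phi|^2|\Delta|^{-c}\,dt<\infty . \]
Every tame distribution is locally $L^p$ for $1\le p<p_G$.
\end{theorem}
\begin{proof}
We may assume that $\phi$ has compact support. Fix a small compact neighborhood $U$ of $1$ in $T(\R)$. Positive powers of $|\Delta|$ are integrable on $\{\sigma\le R\}$. So it suffices to show, for every $c<\ell/d$, that $\int_{tU}|\phi|^2\le C|\Delta(t)|^c$ when $\sigma(t)\le R$. If this fails, there is a sequence $t$ with $\epsilon:=|\Delta(t)|\to0$ and $\int_{tU}|\phi|^2\ge\epsilon^c$.

Write $|\Delta_i(t)|=\epsilon^{\lambda_i+o(1)}$. Then $\lambda_i\ge0$ and $\sum\lambda_i=1$. Let $J=\{i:\lambda_i>0\}$. As in Step 1 of Lemma \ref{lem:normal}, choose Levi charts for $J$ with constant characters and with $t=st_0$, $s\in T_J(\R)$. Every character takes a value in $\OO^\times$ on $t_0$. Take the normal frame with $\hbar=1$, $\cB=\OO$ and $W_k=0$. The sequence $s$ has exponents $(\lambda_j)_{j\in J}$.

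Multiply $\phi$ by a fixed cutoff in $z\in S(\R)$ that equals $1$ on $tU$. By \eqref{eq:levi} and Theorem \ref{thm:L2}(i), the result is bounded for $\cA_1$. Apply Lemma \ref{lem:dilate} with $\gamma=1$ and $\eta=\sigma_J(s)$, and then Proposition \ref{prop:descent}. As in the proof of that proposition, this gives $\int_{tU}|\phi|^2\preccurlyeq\epsilon^{g_J(\lambda)}$. The values of $w_K$ listed above show that $c_K\ge\ell/d$ for every connected $K\subset I$. So $g_J(\lambda)\ge\ell/d>c$, a contradiction.

The last assertion follows from \eqref{eq:LpL2} and Theorem \ref{thm:L2}(ii), since $2/(2-\ell/d)=p_G$.
\end{proof}

\begin{remark}
The integrability statements extend to quasi-split reductive groups such as $\mathrm{GL}_n$. The real points of such a group are covered by finitely many translates of the image of $G(\R)\times Z$, where $G$ is the simply connected cover of the derived group and $Z$ is the identity component of the real center. A bi-Whittaker distribution that is finite under the center of the enveloping algebra pulls back to a finite sum of products of smooth functions on $Z$ with $\Zg$-finite bi-Whittaker distributions on $G(\R)$. The two characters may then differ, but the upper bounds use only Sections \ref{sec:L2} and \ref{sec:Lp}, which allow this.
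\end{remark}

\end{document}
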